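\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=27mm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\hf}{\tfrac12}

\title{\bf Finiteness and uniqueness for Ramanujan-type series\\ for $1/\pi^2$, $1/\pi^3$ and $1/\pi^4$ of geometric origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Ramanujan-type series for $1/\pi^k$ is expected to come from a Tate class in a hypergeometric motive of rank $2k+1$. For $k=1$ such classes occur at infinitely many algebraic arguments. We prove that for $k=2$ they occur at only finitely many, in all fourteen families and with no bound on the degree. We also prove that the families of Cullen's and Zhao's series for $1/\pi^4$ have a Tate class at no more than one algebraic argument each, and we give bounds of this kind for the other families with $k\ge3$ in which a series is known. These are cases of the Zilber--Pink conjecture for algebraic cycles. The proofs use one prime for each family, and the Newton polygons of Frobenius eigenfunctions.
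\end{abstract}
\noindent\textbf{Keywords:} Ramanujan-type series, hypergeometric motives, Tate classes, Zilber--Pink conjecture, Frobenius structures

\section{Introduction and preliminaries}

Let $\alpha=(\alpha_1,\dots,\alpha_n)$ consist of $n=2k+1$ rationals in $(0,1)$ with $\prod_i(X-e^{2\pi i\alpha_i})\in\Z[X]$. A \emph{Ramanujan-type series} in the family $\alpha$ is an identity
\[
\sum_{j\ge0}\frac{(\alpha_1)_j\cdots(\alpha_n)_j}{j!^{\,n}}\,P(j)\,z^j=\frac1{\pi^k},
\]
where $z$ is algebraic and $P$ is a polynomial of degree $k$ with algebraic coefficients. For $k=1$ complex multiplication supplies infinitely many. For $k=2$ there are fourteen families, $\alpha=(a,b,\frac12,1-b,1-a)$ with $a\le b\le\frac12$, and the work of Guillera, Almkvist and Zudilin has produced seventeen arguments, divergent ones included \cite{AG,DPVZ}. For $k\ge3$ the survey \cite{CG} lists six, shown in Table~\ref{tab:five}. The best known is Cullen's series
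\[
\sum_{j\ge0}\frac{(\frac12)_j^7(\frac14)_j(\frac34)_j}{j!^9}\,\frac{43680j^4+20632j^3+4340j^2+466j+21}{4096^j}=\frac{2048}{\pi^4}.
\]
Au \cite{Au} proved the series of Gourevich, Cullen and Zhao, and Shalev \cite{Sh} extended those of Cullen and Zhao to identities with four parameters. These results do not say whether the series are isolated or are the first members of infinite lists, as Ramanujan's were.

We study this question for the motives behind the series. Let $M_\alpha(z)$, $z\ne0,1$, be the hypergeometric motive with parameters $(\alpha;1,\dots,1)$, twisted to have weight $0$. It is the pure part of the primitive middle cohomology of a toric hypersurface \cite{BCM,RV,AbG}, and its Hodge numbers are $(1,\dots,1)$ \cite{Fe}. We call $z\in\overline\Q\setminus\{0,1\}$ a \emph{Tate point} if every $p$-adic realisation of $M_\alpha(z)$ contains a nonzero vector fixed by an open subgroup of the Galois group. This holds, for instance, if $M_\alpha(z)$ contains a nonzero algebraic class. A series is \emph{geometric} if its argument is a Tate point. For $k=1$ the Tate points are the CM points. For $k=2$, Demb\'el\'e, Panchishkin, Voight and Zudilin \cite{DPVZ} observed the Tate factor numerically in the $L$-functions attached to known series.

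Every Ramanujan-type series is expected to be geometric. This is a transcendence problem of the same nature as Grothendieck's period conjecture, and we do not prove it. Our theorems are unconditional statements about Tate points.

\subsection*{Main results}

\begin{theorem}\label{thm:two}
Each of the fourteen families with $k=2$ has only finitely many Tate points in $\overline\Q$. Hence only finitely many algebraic numbers are arguments of geometric Ramanujan-type series for $1/\pi^2$.
\end{theorem}

\begin{theorem}\label{thm:five}
Each of the families {\rm U}, {\rm C}, {\rm Z}, {\rm Z}$'$ of Table~\ref{tab:five} has at most one Tate point in $\overline\Q$. Such a point is rational, and is congruent modulo $p^2$ to the listed argument. The family {\rm G} has at most two Tate points, one congruent to $1/64$ and one to $64$ modulo a fixed prime above $5$ squared.
\end{theorem}

\begin{table}[ht]\centering\small
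\caption{The families with $k\ge3$ in which a series is known. Exponents denote repetition.}\label{tab:five}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lllll@{}}\toprule
 & $\alpha$ & known $z$ & series & $p$\\\midrule
G & $(\frac12)^7$ & $1/64$, $64$ & Gourevich's for $1/\pi^3$, and its companion & $5$\\
U & $(\frac12)^5,\frac13,\frac23$ & $27/4$ & Zhao's upside-down series for $\pi^4$ & $5$\\
C & $(\frac12)^7,\frac14,\frac34$ & $1/4096$ & Cullen's for $1/\pi^4$ & $7$\\
Z & $(\frac12)^5,\frac13,\frac23,\frac14,\frac34$ & $-27/256$ & Zhao's for $1/\pi^4$ & $7$\\
Z$'$ & $(\frac12)^5,\frac15,\frac25,\frac35,\frac45$ & $-3125/1024$ & Zhao's upside-down series for $\zeta(5)$ & $7$\\\bottomrule
\end{tabular}
\end{table}

So if all Ramanujan-type series are geometric, then the arguments of Cullen, Zhao and Gourevich are the only ones in their families, over any number field.

A Hodge class in $M_\alpha(z)$ imposes $k$ conditions on the single parameter $z$. For $k\ge2$ the Zilber--Pink conjecture for variations of Hodge structure therefore predicts finitely many such points; see \cite{BKU}, where the positive-dimensional part of the Hodge locus is treated. Our theorems prove this prediction for algebraic classes. For example, $(a,b)=(\frac16,\frac13)$ is the invariant primitive cohomology of the Dwork sextic fourfolds, so only finitely many of these fourfolds over $\overline\Q$ have a nonzero algebraic class there. Finiteness among points of \emph{bounded degree} follows from Cadoret and Tamagawa \cite{CT}. The closest work we know is that of Xiao and Wu \cite{XW}, who prove the uniqueness of an attractor point among the $\Q_{31}$-points of a family of threefolds and leave the case of all algebraic parameters open.

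\subsection*{Method}
A Tate class gives a $p$-adic solution of the hypergeometric equation which is an eigenfunction of Frobenius and has a zero of order $k$ (\S\ref{sec:frob}). Frobenius makes the Newton polygon of such a solution self-similar, with a drop of exactly $k$ in each period (\S\ref{sec:newton}). A ramified zero of order $k$ uses up this whole drop, which is a very strong condition. An unramified one gives $k$ equations over $\F_p$ in two unknowns (\S\ref{sec:finite}). The division into these two cases, and the use of $z$ modulo $p^2$, follow the work of Raynaud \cite{Ra}, Coleman \cite{Co} and Buium \cite{Bu} on the Manin--Mumford conjecture. The Frobenius operator is a form of Dwork's. Section~\ref{sec:inf} treats the remaining discs, and Section~\ref{sec:proofs} contains the proofs of the theorems.

\subsection*{Further questions}
We do not prove that the known arguments are Tate points. We also do not determine the finite sets of Theorem~\ref{thm:two}, or treat the other families with $k\ge3$.

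\section{The Frobenius operator}\label{sec:frob}

Let $N$ be the common denominator of the $\alpha_i$, and let $p\ge k+2$ be a prime not dividing $N$. Let $K$ be the completed maximal unramified extension of $\Q_p$, with ring of integers $W$, Frobenius $\sigma$ and $\ord p=1$. We fix an embedding of $\overline\Q$ in $\overline K$. With $\theta=z\,d/dz$, the hypergeometric operator is $L=\theta^n-z\prod_i(\theta+\alpha_i)$. For $0\le r<p$ put
\[
G_0(x)=\prod_{i=1}^n\frac{\Gamma_p(\alpha_i+x)\,\Gamma_p(1)}{\Gamma_p(\alpha_i)\,\Gamma_p(1+x)},\qquad
G_r(x)=G_0(x)\prod_{i=1}^n\frac{(\alpha_i+x)_r}{(1+x)_r}.
\]
These lie in $\Z_p[[x]]$, because the $i$-th factor of $G_0$ is the limit of $\prod_{0<j<A,\ p\nmid j}(1+x/j)$ as the integer $A$ tends to $\alpha_i$. Define
\begin{equation}\label{eq:Phi}
\Phi f=\sum_{r=0}^{p-1}z^r\,G_r(\theta)\bigl[f^\sigma(z^p)\bigr].
\end{equation}
Let $0\le\rho_i<p$ satisfy $\rho_i\equiv-\alpha_i\pmod p$. The numbers $(\alpha_i+\rho_i)/p$ are a permutation of the $\alpha_i$. So telescoping and the functional equation of $\Gamma_p$ give
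\[
L\circ\sum_r z^rG_r(\theta)=G_0(\theta)\circ\Bigl(\theta^n-z^p\prod_i(\theta+p\alpha_i)\Bigr),
\]
and $\Phi$ carries solutions to solutions. Since $\theta^j[f^\sigma(z^p)]=p^j(\theta^jf^\sigma)(z^p)$, reduction modulo $L$ shows that $\Phi$ is a Frobenius structure, convergent for $|1-z^p|>|p|$. Its matrix in the basis $1,\theta,\dots,\theta^{2k}$ has column $j$ divisible by $p^j$. Its eigenvalues at $z=0$ are $1,p,\dots,p^{2k}$.

A \emph{finite disc} is a residue disc $z=\omega(1+t)$, $|t|<1$, where $\omega$ is the Teichm\"uller lift of some $\bar z\in\overline\F_p^\times$. In the discs at $0$ and $\infty$ we put $t=z$ and $t=1/z$. For each disc, let $V$ be the $\Q_p$-space of convergent solutions $f=\sum f_it^i$, $f_i\in K$, with $\Phi f=p^kf$. Here the exponents $i$ may lie in $\frac12\Z$ when $\bar z=1$, and in $\frac1N\Z$ at $\infty$. At $0$ the only solution without logarithms has eigenvalue $1$, so $V=0$.

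\begin{lemma}\label{lem:tate}
If $z_0$ is a Tate point, then in its residue disc some nonzero $f\in V$ vanishes to order at least $k$ at $z_0$.
\end{lemma}
\begin{proof}
For $p\nmid N$ the hypersurfaces of \cite{BCM} are nondegenerate away from $0,1,\infty$, so they have smooth toric compactifications. At $1$ they acquire one ordinary double point. At $0$ and $\infty$ they undergo a toric degeneration into simplices of volume prime to $p$. Hence over each disc, after a tame base change in the three singular ones, there is a proper log smooth model of Cartier type. Its relative log crystalline cohomology gives a Frobenius structure on the Gauss--Manin connection, and the Hyodo--Kato isomorphism of a fibre is parallel transport from the centre \cite{HK,Og}. By the semistable comparison theorem \cite{Ts,Be}, a Tate class gives a vector in $F^0$ that is fixed by Frobenius and killed by monodromy. This vector is the value at $z_0$ of a Frobenius-fixed horizontal section $v$ without logarithms.

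Euler's integrand is a holomorphic form, so it gives a section $\Omega$ of $F^k$ with $L\Omega=0$. By Griffiths transversality $\Omega,\dots,\theta^{k-1}\Omega$ lie in $F^1=(F^0)^\perp$. Therefore the solution $f=\langle v,\Omega\rangle\ne0$ vanishes to order $k$ at $z_0$.

Finally $L$ is irreducible \cite{BH}, so its Frobenius structure is unique up to a scalar \cite{Dw}, \cite[\S2.3]{Ke}. Comparing determinants, $\Phi$ is $p^k$ times a unit times the geometric Frobenius. We absorb the unit by multiplying $f$ by an element of $K^\times$.
\end{proof}

We now define the polynomials that control the reduction modulo $p$. Put
\[
\A_i(z,x)=\sum_{r<p}z^r(r+x)^iG_r(x),\qquad E_i(z,Y)=[x^k]\,e^{Yx}\A_i(z,x),\qquad \A_0=\sum_ja_j(z)x^j,
\]
and $H=a_0^2+a_0\,\theta a_1-a_1\,\theta a_0$. Unless we say otherwise, these are taken modulo $p$. Let
\[
\mathcal Z=\{(\bar z,Y)\in\overline\F_p^\times\times\overline\F_p:\ E_0=\dots=E_{k-1}=0\}.
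\]
A point of $\mathcal Z$ is \emph{simple} if $\partial_YE_i\ne0$ there for some $i<k$.

Counting the factors of $G_0$ in each residue class gives, modulo $(p,x^{p-1})$,
\begin{equation}\label{eq:G}
G_r(x)\equiv x^n\,\mathcal G(x+r),\qquad \mathcal G(X)=\prod_{i=1}^n\frac{(-1)^{\rho_i}\rho_i!}{X(X-1)\cdots(X-\rho_i)}.
\end{equation}
So $E_i(1,0)$ is the sum of the finite residues of $X^i(X-X^p)^k\mathcal G(X)$. This function has degree $i-k-\frac{p+1}2$, and therefore
\begin{equation}\label{eq:ten}
E_i(1,0)=0\qquad(0\le i\le k).
\end{equation}

\section{Newton polygons}\label{sec:newton}

In a finite disc let $m$ be the multiplicity of $\bar z$ as a zero of $a_0$, and put $s_*=1/(p+m)$. At $\infty$ put
\[
m=-\min_i\rho_i,\qquad \nu(r)=\#\{i:\rho_i<r\},\qquad s_*=\min_{-m<r<p}\frac{\nu(r)}{r+m}.
\]
Let $0\ne f\in V$ and $w(s)=\min_i(\ord f_i+is)$. A zero of $f$ is \emph{inner} if $\ord t\ge ps_*$ and \emph{outer} otherwise. Let $d$ be the abscissa of the vertex of the Newton polygon that separates the two kinds. We say that a point is \emph{attained} if it is one of the points $(i,\ord f_i)$.

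\begin{lemma}\label{lem:newton}
For $0<s<s_*$ we have $w(s)=w(ps)+ms-k$. Suppose that $f$ has an outer zero $t_0$ of order at least $k$. Then all zeros with $|t|=|t_0|$ have order exactly $k$. Moreover the first outer segment runs from abscissa $d$ to $pd+m$ and drops by $k$, and the $k+1$ points that cut it into $k$ equal parts are attained.
\end{lemma}
\begin{proof}
Consider \eqref{eq:Phi} on the circle $\ord t=s<s_*$. In a finite disc, $z^p-\omega^p$ is $\omega^pt^p$ up to a smaller term, and each power of $\theta$ raises the valuation by at least $1-ps>ms$. So the term $a_0(z)f^\sigma(z^p)$ dominates. At $\infty$ we have $\Phi t^i=\sum_rG_r(-pi)t^{pi-r}$, where $G_r(-pi)$ is divisible by $p^{\nu(r)}$ and is a unit for $r\le-m$. So $r=-m$ dominates.

In both cases $(i,a)\mapsto(pi+m,a-k)$ is a bijection from the attained points on the supporting line of slope $-ps$ to those on the supporting line of slope $-s$. This gives the formula. It also shows that the zeros with $s\le\ord t<ps$ account for a drop of exactly $k$.

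Choose $s$ so that $t_0$ is one of these zeros. In the local parameter (which is $t$ or a root of $t$), the norm of $t_0$ to $K$ has valuation at least $1$. So $t_0$ and its conjugates already account for a drop of at least $k$. Hence the corresponding Weierstrass factor of $f$ is the $k$-th power of an Eisenstein polynomial, and there are no other zeros in this range. As $k<p$, the $k+1$ division points of its segment are attained. The bijection transports this to the first outer segment.
\end{proof}

\section{The finite discs}\label{sec:finite}

In this section either $k=2$ and $p\ge7$, or $k\in\{3,4\}$ and $p=2k-1$. We assume the following.
\begin{enumerate}
\item[(A)] At every $\bar z\ne0$ we have $m<k$, and $H$ vanishes to order less than $m+(p-1)/k$.
\item[(B)] At $\bar z=1$ we have $m\le1$, and the point $(1,0)$ of $\mathcal Z$ is simple.
\end{enumerate}

\begin{proposition}\label{prop:alt}
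Let $0\ne f\in V$ vanish to order at least $k$ at a point $z_0\ne1$ of a finite disc. Then one of the following holds.
\begin{enumerate}
\item[(a)] $f\in K[[t]]$ and $z_0=\omega(1+py_0)$ with $y_0\in W$, and $(\bar z,-\bar y_0^{\,p})\in\mathcal Z\setminus\{(1,0)\}$.
\item[(b)] $\bar z\ne1$ and $a_0(\bar z)\ne0$, and $\A_1/\A_0\bmod x^{k+1}$ has degree exactly $1$ at $\bar z$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction modulo $p$.} First let $f\in V\cap K[[t]]$ be any element with $w(1)=k$. Let $\Pi(y)$ be the reduction of $p^{-k}f|_{t=py}$, and let $e$ be its degree. The integral functions on the disc $\ord t\ge1/p$ have the orthonormal basis $t^iy^j$, $0\le i<p$, where now $y=t^p/p$. Modulo $p$ we have $t^p=0$ and $\log(1+t)=y+\lambda$, with $\lambda=\sum_{0<j<p}(-1)^{j-1}t^j/j$. So \eqref{eq:Phi} shows that $f$ is integral on this disc, and that
\begin{equation}\label{eq:red}
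f\equiv\sum_{i<p}\frac{\lambda^i}{i!}\,\A_i(\bar z,\partial_y)\,\Pi^\sigma(y)=:\sum_{i<p,\ j}c_{ij}t^iy^j\pmod p.
\end{equation}
Thus $\ord f_{pj+i}\ge-j$, with equality exactly when $c_{ij}\ne0$. Since $\ord f_e=k-e$ and $p\ge k+2$, we get $e\le k$. Since $\ord f_i\ge k-i$, we get
\begin{equation}\label{eq:lin}
\A_i(\bar z,\partial_y)\Pi^\sigma\big|_{y=0}=0\quad(i<k),\qquad \A_k(\bar z,\partial_y)\Pi^\sigma\big|_{y=0}=\Pi^{(k)}.
\end{equation}

The coefficient of $y^e$ in \eqref{eq:red} is a nonzero multiple of $a_0$. As $m<k$, \eqref{eq:lin} excludes $e=0$. The coefficient of $y^{e-1}$ is a nonzero multiple of $\phi=a_1+(\lambda+c)a_0$ for some constant $c$, and
\[
a_0\,\theta\phi-\phi\,\theta a_0=H+O(t^{p-1+2m}).
\]
So if $\phi=O(t^i)$ with $i\le p$, then $H=O(t^{i+m-1})$. By (A),
\begin{equation}\label{eq:low}
\bigl(p(e-1)+i,\ 1-e\bigr)\ \text{ is attained for some }\ i<1+(p-1)/k.
\end{equation}
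For $k\ge3$ this excludes $e=1$. So $k/2\le e\le k$ in all cases.

\smallskip\emph{Step 2: the disc $\bar z=1$.} Here $f=g+c\,\delta$, where $g$ is a power series and $\delta$ is the solution with exponent $k-\frac12$. Both summands lie in $V$. Write $\delta=\tau^{k-1/2}(1+\sum_{j\ge1}\delta_j\tau^j)$ with $\tau=\log z$. Up to a constant and the sign of $\tau$, $\delta$ is the convolution of the functions $(1-e^{-\tau})^{-\alpha_i}$, as one sees from the Laplace transform (cf.\ \cite{No}). Hence
\[
\ord\delta_j\ge-\tfrac j{p-1}-\ord(k+\hf)_j\ge-\tfrac{3j}4 .
\]
Formula \eqref{eq:red} also holds for $p^{1/2}\delta$, with $\Pi=y^{k-1/2}$, on the circle $\ord t=1/p$, provided that $c\neq0$ and up to a unit factor.

Scale $f$ so that $w(1)\in\{k,k-\frac12\}$. In the first case let $e$ be the degree of the polynomial $\Pi$ of $g$, and in the second put $e=k-\frac12$. We then have
\begin{equation}\label{eq:bds}
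\ord f_i\ge-\tfrac ip\quad(i\in\Z),\qquad \ord f_i\ge\pm\hf-\tfrac ip\quad(i\notin\Z),
\end{equation}
with the sign $+$ in the first case and $-$ in the second.

In every finite disc, $(e,\lfloor k-e\rfloor)$ is now the vertex at which the zeros with $\ord t\ge1$ end. By \eqref{eq:bds} and the bound on $\delta_j$, the remaining zeros have $\ord t\le\frac23$, or $\ord t\le\frac45$ if $\bar z=1$. These bounds are less than $ps_*$, by (A) and (B). So the inner zeros are those with $\ord t\ge1$, and $d=e$.

\smallskip\emph{Step 3: outer zeros.} Suppose $z_0$ is outer, and consider the segment of Lemma~\ref{lem:newton}.

If $d<k$ is an integer, the segment reaches height $1-d$ at abscissa
\[
pd+m-\frac{(p-1)d+m}k\ \ge\ p(d-1)+1+\frac{p-1}k .
\]
The point \eqref{eq:low} then lies below it, which is impossible.

Let $d=k-\frac12$. If $p=2k-1$, the division points have horizontal spacing $2k-3+(m+1)/k$. This lies in $\frac12\Z$ only for $k=4$ and $m=1$. Then $(20,-3)$ is attained, contradicting \eqref{eq:bds}. If $k=2$, then (B) says that $[x]\A_i(1,x)\ne0$ for $i=0$ or $1$. By \eqref{eq:red} for $p^{1/2}\delta$, a point $(\frac p2+i,-1)$ with $i\le1$ is attained. It lies to the left of the midpoint of the segment, which is again impossible.

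So $d=k$, and the spacing is $p-1+m/k$. If $m\ne0$, this forces $\bar z=1$ and $k=2$. Then $(p+\frac32,-1)$ is attained, contradicting \eqref{eq:bds}. Hence $m=0$, and the division points are $(k+j(p-1),-j)$. This means that $c_{ij}=0$ for $i+j<k$ and $c_{ij}\ne0$ for $i+j=k$. So $\A_0(\bar z,\partial_y)\Pi^\sigma$ is a multiple of $y^k$, and $\A_i/\A_0\bmod x^{k+1}$ has degree exactly $i$ for $i\le k$. In particular $\A_0,\dots,\A_k$ form a basis of $\overline\F_p[x]/(x^{k+1})$, so $\bar z\ne1$ by \eqref{eq:ten}. This is (b).

\smallskip\emph{Step 4: inner zeros.} Suppose $z_0$ is inner and $f\in K[[t]]$. As $f$ has at most $k$ inner zeros, $z_0$ has no other conjugates, so $y_0\in W$. Also $\Pi$ is a multiple of $(y-\bar y_0)^k$. Then \eqref{eq:lin} says that $(\bar z,-\bar y_0^{\,p})\in\mathcal Z$ and that $E_k\ne0$ there. By \eqref{eq:ten} this point is not $(1,0)$, and we have (a).

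It remains to exclude $\bar z=1$ with $c\ne0$. Use the coordinate $y=\tau/p$. In it, $\delta$ is proportional to $y^{k-1/2}(1+O(py))$, so it has no inner zero and $g\ne0$. In the variable $t^{1/2}$, $f$ has at most $2k$ inner zeros. Let $y_0$ be the coordinate of $z_0$.

Suppose $|y_0|=1$. Then $t_0^{1/2}$ is ramified, so it is quadratic and $d=k$. On the residue disc of $y_0$, the functions $g+c\delta$ and $g-c\delta$ have zeros of order $k$ at two points at some distance $\epsilon<1$, and no other zeros. Normalise them to have norm $1$. At $y_0$ their difference $2c\delta$ has absolute value $\epsilon^k$, and its $(k-1)$-th derivative has absolute value $\epsilon$. Since $|\delta^{(k-1)}(y_0)|\le|\delta(y_0)|\ne0$, this is impossible.

Suppose $|y_0|<1$. If $t_0^{1/2}\notin K$, then $d=k$ and $\Pi$ is a multiple of $y^k$. If $t_0^{1/2}\in K$, then $\ord y_0\ge1$, and $|\delta^{(j)}(y_0)|<|\delta^{(k-1)}(y_0)|$ for $j<k-1$. (When $p=2k-1$, the derivatives of positive order gain one factor $p$. This is harmless, since then $k\ge3$.) The same inequalities hold for $g$, because $g^{(j)}(y_0)=-c\delta^{(j)}(y_0)$ for $j<k$. So in both cases the polynomial of the normalised $g$ is $Ay^k+By^{k-1}$. By \eqref{eq:lin}, \eqref{eq:ten} and (B), first $B=0$ and then $A=0$. This is a contradiction.
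\end{proof}

\begin{proposition}\label{prop:lift}
In case {\rm(a)}, a simple point of $\mathcal Z$ comes from at most one $z_0$. If $k=2$, every point of $\mathcal Z$ comes from only finitely many $z_0$.
\end{proposition}
\begin{proof}
Let $V^\circ$ be the lattice of $f\in V\cap K[[t]]$ with $w(1)\ge k$. The map $f\mapsto\Pi_f$ is injective on $V^\circ/p$. Fix a normalised $f_0$ as in (a), put $\eta=y-\bar y_0$, and complete $f_0$ to a basis $f_0,g_1,\dots,g_h$ of $V^\circ$. By the last equation of \eqref{eq:lin}, the polynomials $\Pi_f$ proportional to $\eta^k$ form a line over $\F_p$. So any solution giving the same point of $\mathcal Z$ is, after scaling, $f=f_0+\sum x_ig_i$ with $x_i\in p\Z_p$. Moreover, no nonzero $\F_p$-combination of the $\Pi_{g_i}$ is proportional to $\eta^k$.

Suppose the point is simple and $f\ne f_0$. Write $f-f_0=p^ag$ with $g$ primitive, and let $\epsilon<1$ be the distance in $y$ between the two zeros. For $j<k$, the $j$-th derivative of $p^{a-k}g$ at $y_0$ has absolute value $\epsilon^{k-j}$. Hence $\Pi_g=A\eta^k+B\eta^{k-1}$. Simplicity and \eqref{eq:lin} give $B=0$, a contradiction.

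Now let $k=2$. Write $\Pi_{f_0}+\sum x_i\Pi_{g_i}=(c+A)\eta^2+B\eta+C$, where $A,B,C$ are linear forms in the $x_i$. Since $m\le1$, one of $E_0,E_1$ has degree $2$ in $Y$ at $\bar z$. So \eqref{eq:lin} gives $C=\kappa B$ for a constant $\kappa$, and the coefficients of $B$ are linearly independent over $\F_p$. By Weierstrass preparation, $f$ has a double zero near $y_0$ only if $\Delta(x)=0$, where $\Delta\in W[[x_1,\dots,x_h]]$ reduces to a unit times $B(B-4\kappa(c+A))$. This reduction is a unit times $B$ or $B^2$. A $\Z_p$-point of $\Delta=0$ is a zero of all the conjugates $\Delta^{\sigma^j}$, and the conjugates of $B$ span all linear forms (Moore's determinant). So $W[[x]]/(\Delta^{\sigma^j})_j$ is finite over $W$, and there are finitely many such points.
\end{proof}

\section{The disc at infinity and the ordinary discs}\label{sec:inf}

At $\infty$, the solutions without logarithms are spanned by series $t^\beta(1+O(t))$, one for each distinct parameter $\beta$. The operator $\Phi$ sends the series for $\beta$ to $G_r(-p\beta)$ times the series for $p\beta-r$, where $r=\lfloor p\beta\rfloor$. If $p\beta-r=\beta$, this factor has valuation $\#\{i:\alpha_i<\beta\}$ for all the families and primes that we use. So such a $\beta$ occurs in $V$ only if exactly $k$ parameters are smaller than $\beta$.

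The inequality $w(s_*)\le\ord f_d+ds_*$ and Lemma~\ref{lem:newton} give
\begin{equation}\label{eq:d}
(p-1)\,d\le k/s_*-m .
\end{equation}

\begin{lemma}\label{lem:inf}
The families of Table~\ref{tab:five} have no Tate point in the disc at $\infty$.
\end{lemma}
\begin{proof}
For G we have $V=0$. For the others $m=-1$, and $s_*=\frac12$ for C while $s_*=1$ for U, Z and Z$'$. The exponents of $f\in V$ lie in $\frac13\Z\setminus\Z$ for U, in $\frac14+\frac12\Z$ for C and Z, and in $\frac15\Z\setminus\Z$ for Z$'$. By \eqref{eq:d}, the number of nonzero inner zeros, in the variable $t^{1/3}$, $t^{1/2}$ or $t^{1/5}$ respectively, is at most $1$ for U, $2$ for C, $1$ for Z and $3$ for Z$'$. This is less than $k$. For an outer zero of order $k$, Lemma~\ref{lem:newton} would make $((p-1)d-1)/k$ a difference of two exponents. But this number has denominator $9$ for U, $8$ for C and Z, and $20$ for Z$'$.
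\end{proof}

\begin{lemma}\label{lem:ord}
Let $k=2$. Consider either a finite disc with $\bar z\ne1$ and $a_0(\bar z)H(\bar z)\ne0$, or the disc at $\infty$ when $p\equiv1\pmod N$ and $a<b<\frac12$. Then $V$ is spanned by one solution $f$, and $f$ has finitely many multiple zeros.
\end{lemma}
\begin{proof}
In a finite disc, $a_0$ and $H$ are the first two leading minors of the matrix of $\Phi$, once column $j$ is divided by $p^j$. So the first two slopes are $0$ and $1$ \cite{Ka}, and by self-duality the slopes are $0,1,2,3,4$. At $\infty$ the slopes were computed above. So $\dim V=1$, and there are solutions $y_0,y_1$ without logarithms such that $\Phi y_j=p^jy_j$.

Write $|\cdot|_s$ for the Gauss norm on $\ord t=s$, and let $s\to0$. By the Cauchy--Binet formula, the vector $\mathbf w$ of maximal minors of the matrix of derivatives of $(y_0)$, $(y_0,y_1)$ or $(y_0,y_1,f)$ satisfies $|\mathbf w|_s\le p^{Cs}|\mathbf w|_{ps}$ for a constant $C$. So $y_0$ and the Wronskians $W_2=W(y_0,y_1)$ and $W_3=W(y_0,y_1,f)$ are bounded. In the same way $|W(y_0,f)|_s=O(1/s)$, while $|f|_s\asymp s^{-2}$ by Lemma~\ref{lem:newton}. A nonzero bounded function over $K$ has no zeros near the boundary, and its absolute value tends to a positive limit there.

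Put $g=f/y_0$, and let $\partial=(y_0^2/W_2)\theta$ be the derivative with respect to $y_1/y_0$. Then $Q=\partial^2g=y_0^3W_3/W_2^3$ is bounded, and so is $\partial Q$. Also $|\partial g|_s=O(1/s)$ and $|g|_s\asymp s^{-2}$.

Let $t_0$ be a multiple zero of $f$ with $s=\ord t_0$ small. By Lemma~\ref{lem:newton} all zeros on its circle are double. So $U=(\partial g)^2/g$ is analytic on that circle, and $|U|_s=O(1)$. Therefore $\partial U=(2Q-U)\,\partial g/g$ has norm $O(s)$. Taylor expansion gives $\partial U(t_0)=\frac43\partial Q(t_0)$, so $|\partial Q(t_0)|=O(s)$.

If there were infinitely many multiple zeros, they would tend to the boundary, and so $\partial Q=0$. Then $y_0f$ would be a quadratic form in $y_0$ and $y_1$. But the differential Galois group contains $\mathrm{SO}_5$ \cite{BH}, so the only quadratic relation among the solutions is the nondegenerate one.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

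By Lemma~\ref{lem:tate} it suffices to count the zeros of order at least $k$ of nonzero elements of $V$, other than $z=0,1,\infty$, over all discs.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We use the prime $p\equiv1\pmod N$ of Table~\ref{tab:two}. The table shows that (A) and (B) hold, and that $D=a_1^2-2a_0a_2$ has a simple zero at $z=0$.

The polynomial $E_0=\frac12a_0Y^2+a_1Y+a_2$ has discriminant $D$, so it is irreducible over $\overline\F_p(z)$. It does not divide $E_1$, since at $z=0$ they have degrees $2$ and $1$. As $m\le1$, $\mathcal Z$ contains no line $z=\bar z$. So $\mathcal Z$ is finite, and case (a) gives finitely many points by Proposition~\ref{prop:lift}.

The coefficients of $x$ and $x^2$ in $\A_1/\A_0$ are $H/a_0^2$ and $-\frac12\theta(D/a_0^2)$. The second is a nonzero rational function. So case (b) occurs in finitely many discs, and Lemma~\ref{lem:ord} applies to each of them.

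At $\infty$ we have $V=0$ if $b=\frac12$, and Lemma~\ref{lem:ord} applies if $a<b<\frac12$. Let $a=b<\frac12$. Then $V$ is spanned by a multiple of
\[
\sum_{j\ge0}\frac{(\frac12)_j^5}{\prod_i(\frac32-\alpha_i)_j}\,t^{j+1/2}.
\]
Here $m=-a(p-1)$ and $s_*\ge2/(p-1)$. So $d=\frac12$ by \eqref{eq:d}, and there are no nonzero inner zeros. The segment of Lemma~\ref{lem:newton} would run over $0\le j\le(p-1)(\frac12-a)$. All coefficients in this range but the last are units, so its midpoint is not attained.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
By Lemma~\ref{lem:inf} only the finite discs matter. Table~\ref{tab:higher} gives the $G_r$, computed from \eqref{eq:G}; they are the same for Z and Z$'$. It shows that (A) and (B) hold and that (b) never occurs. It also lists $\mathcal Z$, all of whose points are simple. So each point of $\mathcal Z$ other than $(1,0)$ gives at most one Tate point, and determines it modulo $p^2$.

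A rational $z$ corresponds to the point $(\bar z,(z^{p-1}-1)/p)$. The listed points are therefore the classes of $1/64$ and $64$ for G, of $27/4$ for U, and of $1/4096$ for C. For Z and Z$'$ they are the classes $2\equiv-27/256$ and $37\equiv-3125/1024$ modulo $49$.

It remains to exclude $37$ for Z and $2$ for Z$'$. Put $\tau=\log(z/z_0)$ and $Y=\frac17\log(z_0^7/z_0^\sigma)$, and write $f=c\,(\tau^4/4!+\kappa\tau^5/5!+\cdots)$ with $c$ a unit. By \eqref{eq:bds}, the omitted terms do not affect $7^{-4}f^\sigma(z^7)$ modulo $49$. With the unreduced $E_i$ and with $\widetilde E_i=[x^5]e^{Yx}\A_i$, the equation $\Phi f=7^4f$ gives
\[
E_i(z_0,Y)+7\kappa^\sigma\widetilde E_i(z_0,Y)\equiv0\pmod{49}\quad(i<4),\qquad\kappa\equiv E_5/E_4\pmod7.
\]
Modulo $(49,x^5)$ we have $G_0=\exp(g_1x+g_3x^3)$. Here $g_1\equiv6\pmod 7$, and $g_3=41$ for Z and $g_3=27$ for Z$'$. The following values depend only on $Y+g_1$ modulo $7$.
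\begin{itemize}
\item For Z, with $z_0\equiv37$ and $Y\equiv3$: $E_0\equiv7\pmod{49}$ and $\widetilde E_0\equiv0\pmod7$.
\item For Z$'$, with $z_0\equiv2$ and $Y\equiv2$: $E_0-3E_1\equiv35\pmod{49}$, while $\widetilde E_0-3\widetilde E_1\equiv5$ and $\kappa\equiv1\pmod7$.
\end{itemize}
Both contradict the congruence. Finally, the set of Tate points is stable under $\mathrm{Gal}(\overline\Q/\Q)$, so a unique Tate point is rational.
\end{proof}

\appendix
\section{The polynomials modulo $p$}

All entries follow from \eqref{eq:G}, and were computed by hand. A string $(c_0,c_1,\dots)$ stands for the polynomial with these coefficients, in increasing degree.

\begin{table}[ht]\centering\small
\caption{The families with $k=2$. The column (B) gives $\partial_YE_0(1,0)$. Where this is zero, it gives $\partial_YE_1(1,0)$, marked with $*$. Always $D(0)=0$.}\label{tab:two}
\renewcommand{\arraystretch}{1.2}
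\begin{tabular}{@{}lcllcc@{}}\toprule
$a,b$ & $p$ & $a_0$ & $H$ & (B) & $D'(0)$\\\midrule
$1/2,\ 1/2$ & 7 & $(1,2,5,6)$ & $(1,0,0,1)^2$ & 5 & 1\\
$1/3,\ 1/2$ & 7 & $(1,1,1)$ & $(1-z)(1,6,6)^2$ & 1 & 2\\
$1/6,\ 1/2$ & 7 & $(1,5)$ & $(1,1,3)^2$ & 3 & 5\\
$1/3,\ 1/3$ & 7 & $(1,4,3)$ & $(1,2,3)^2$ & 6 & 5\\
$1/6,\ 1/6$ & 7 & $(1,2)$ & $(1,5)^2$ & 6 & 6\\
$1/5,\ 2/5$ & 11 & $(1,5,10)$ & $(1,2,3,4)^2$ & 1 & 7\\
$1/10,\ 3/10$ & 11 & $(1,1)$ & $(1,7,10)^2$ & 3 & 5\\
$1/4,\ 1/2$ & 13 & $(1,5,6,9)$ & $(1-z)(1,4,10,3,11)^2$ & 3 & 10\\
$1/4,\ 1/4$ & 13 & $(1,7,6,8)$ & $(1,10,8,5)^2$ & 8 & 11\\
$1/4,\ 1/3$ & 13 & $(1,3,5,4)$ & $(1-z)^3(1,5,5)^2$ & $3^*$ & 9\\
$1/6,\ 1/4$ & 13 & $(1,10,9)$ & $(1-z)(1,4,5)^2$ & 1 & 6\\
$1/6,\ 1/3$ & 13 & $(1,8,1)$ & $(1,9,3,8)^2$ & 10 & 10\\
$1/12,\ 5/12$ & 13 & $(1,4)$ & $(1,3,4,8)^2$ & $7^*$ & 12\\
$1/8,\ 3/8$ & 17 & $(1,7,10)$ & $(1,10,10,1,5)^2$ & $15^*$ & 3\\\bottomrule
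\end{tabular}
\end{table}

\begin{table}[ht]\centering\small
\caption{The families of Table~\ref{tab:five}. The $G_r$ are taken modulo $(p,x^{k+1})$, and those not shown vanish. Write $\A_1/\A_0=\sum\beta_jx^j$. Then $\Sigma$ is the set of $\bar z\ne0$ with $a_0\ne0$ and $\beta_2=\beta_3=0$, and the last row shows why (b) fails on $\Sigma$.}\label{tab:higher}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}lllll@{}}\toprule
 & G & U & C & Z, Z$'$\\\midrule
$G_0$ & $(1,3,2,4)$ & $(1,2,2,2)$ & $(1,2,2,2,2)$ & $(1,6,4,0,6)$\\
$G_1$ & $(2,0,4,0)$ & $(4,3,2,3)$ & $(6,4,3,4,3)$ & $(3,5,1,1,2)$\\
$G_2$ & $(1,2,2,1)$ & $(0,1,3,0)$ & $(0,6,0,4,1)$ & $(0,4,5,4,0)$\\
$G_3$ & & & $(0,3,0,3,1)$ & $(0,0,3,3,6)$\\
$a_0$ & $(1+z)^2$ & $1-z$ & $1-z$ & $1+3z$\\
$H$ & $(1+z)^2(1,1,1)$ & $(1,3,3,4)$ & $(1,4,6,3,1)$ & $(1,0,3,5)$\\
$\mathcal Z\setminus\{(1,0)\}$ & $\{(4,2),(4,3)\}$ & $\{(3,2)\}$ & $\{(1,4)\}$ & $\{(2,2),(2,3)\}$\\
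$\Sigma$ & $\emptyset$ & $\{3\}$ & $\{6\}$ & $\{3\}$\\
on $\Sigma$ & & $\beta_1=0$ & $\beta_4\ne0$ & $\beta_4\ne0$\\\bottomrule
\end{tabular}
\end{table}

The sets $\mathcal Z$ are found as follows. In each case the computation is finished by substituting into the remaining equations.
\begin{itemize}
\item For G, $E_2-2E_1=(Y^2+1)(z^2-2Yz-1)$.
\item For U, $E_2-E_1=Y(z-1)\bigl((z-2)Y-z+1\bigr)$.
\item For C, put $F(\tau)=(ze^\tau-1)^3(Y+\tau)^3/6$. Then $E_2-E_1=F'(0)+F(0)$ and $E_3-E_2=F''(0)+F'(0)$. Their vanishing forces $z=1$, or $Y=0$, or $(z,Y)=(5,6)$.
\item For Z and Z$'$, regard the four equations as linear in the powers of $Y$. Put $h=(1,4,5,0,3)$, $h_1=(6,2,2,0,4)$, $h_2=(4,0,0,5,5)$ and $h_3=(0,3,6,6,0,6)$. If $(1-z)h\ne0$, Cramer's rule gives
\[
(Y^3/6:Y^2/2:Y:1)=(h_3:h_2:-h_1:h).
\]
But $2hh_2-h_1^2$ and $3hh_3+h_1h_2$ have no common zero other than $z=1$. This leaves $z=1$ and the zeros $2$, $3$ and $1\pm\sqrt{-1}$ of $h$.
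\end{itemize}

\clearpage
\end{document}
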